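\documentclass[aps,pra,onecolumn,notitlepage,amsmath,amssymb]{revtex4-2}
\usepackage{hyperref}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title{Copy-optimal algorithm for fidelity estimation of two quantum states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fidelity is the standard measure for comparing two quantum states, yet the number of copies needed to estimate it has not been determined. The best known bounds for additive error $\epsilon$ are $O(r^2/\epsilon^2)$ when both unknown states have rank at most $r$, and $O(r^2\log^2(1/\epsilon)/\epsilon^4)$ when only one of them does. Here we give an algorithm that uses $O\big(r^2/(\epsilon^2L^2\max\{1,\epsilon^2L^2\})\big)$ copies, where $L=1+\ln r$ and $r$ bounds only the smaller rank. The states need not commute, and the cost depends on neither the system size nor a condition number. The bound matches Wang's lower bound up to a constant factor, and so settles the copy complexity of fidelity estimation. The algorithm is a single collective measurement, for which we do not claim an efficient circuit.
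\end{abstract}

\maketitle

\section{Introduction}

Many tasks in quantum information end with a comparison of two states. One checks a prepared state against its target, a channel output against its input, or one device against another. The usual figure of merit is the fidelity \cite{uhlmann}. For density matrices $\rho_1,\rho_2$ of dimension $d$, with $d=2^N$ for $N$ qubits, it is
\begin{equation}
F=F(\rho_1,\rho_2)=\Tr\sqrt{\sqrt{\rho_1}\,\rho_2\sqrt{\rho_1}},
\end{equation}
that is, the sum of the square roots of the eigenvalues of $\rho_1\rho_2$. When both states are unknown, the basic resource is the number of copies consumed in finding $F$ to additive error $\epsilon$.

The direct route is tomography, which takes of order $d^2$ copies at fixed accuracy \cite{tomo}. Algorithms with cost polynomial in the rank were given in Refs.~\cite{wzc,gp}. For commuting states, Mukhopadhyay, Roy and Pati \cite{mrp} proposed a scheme based on density matrix exponentiation and interferometry, with a stated cost $O(\kappa^2N^2/\epsilon^7)$, where $\kappa$ is a condition number. For general states whose smaller rank is $r$, Utsumi, Nakata, Wang and Takagi \cite{unwt} showed that $O(r^2\log^2(1/\epsilon)/\epsilon^4)$ copies suffice. Lowe and Tan \cite{lt} obtained $O(r^2/\epsilon^2)$ when \emph{both} ranks are at most $r$, and left open the dependence on the smaller rank. When one state is classically known, $O(r^2/\epsilon^2)$ does hold for the smaller rank \cite{wangref,leejo}.

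Nearly quadratic lower bounds were found by Lee and Jo \cite{leejo} and by Wang \cite{wanglb}. The sharpest is Theorem 1.7 of Ref.~\cite{wanglb}. For $r$ above and $\epsilon$ below universal constants, estimating the fidelity of two $r$-dimensional states with bounded error probability requires
\begin{equation}\label{lower}
\Omega\!\left(\frac{r^2}{\epsilon^2\log^2 r\,\max\{1,\epsilon^2\log^2 r\}}\right)
\end{equation}
copies. This rate has been attained for spectrum estimation by Bakshi, Singh and Tan \cite{bst}, and for the trace distance of two states that both have rank at most $r$ by Chen, Gao and Wang \cite{cgw}. For fidelity, to our knowledge, it has been attained for growing $r$ only at fixed $\epsilon$, with one state known and maximally mixed on its support \cite{leejo}.

In this work we attain it for two unknown states, at every accuracy, and in terms of the smaller rank.

\medskip
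\noindent\textbf{Theorem.} \emph{Given an integer $1\le r\le d$ and $0<\epsilon\le1$, put $L=1+\ln r$. The algorithm of Section~\ref{alg} uses}
\begin{equation}\label{main}
O\!\left(\frac{r^2}{\epsilon^2L^2\max\{1,\epsilon^2L^2\}}\right)
\end{equation}
\emph{copies of $\rho_1$ and $\rho_2$, with a universal implied constant. Whenever $\min\{\rank\rho_1,\rank\rho_2\}\le r$, its output is within $\epsilon$ of $F(\rho_1,\rho_2)$ with probability at least $9/10$.}
\medskip

The general plan, which is to approximate a functional and estimate the approximation without bias from a Poisson number of samples, comes from classical statistics \cite{classical}. Estimating traces of products by cyclic permutations is due to Ekert \emph{et al.}~\cite{ekert}, and the variance decomposition of the averaged observables to Gu\c{t}\u{a} and Butucea \cite{gb}. The closest work is Ref.~\cite{cgw}, which also measures such an observable on labelled copies and bounds its variance through Taylor coefficients and cycle counting. It approximates the absolute value of the Hermitian matrix $\rho_1-\rho_2$ after a tomography stage. Fidelity instead involves the square root of a non-Hermitian product. Our main contribution is an approximation of it whose error depends only on the smaller rank, and whose statistical fluctuations can be bounded with no assumption on rank or dimension.

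Section~\ref{method} constructs the approximation and the observable. Section~\ref{alg} lists the steps of the algorithm, and Section~\ref{analysis} proves the theorem. Section~\ref{example} works out two cases by hand. Section~\ref{disc} compares the result with earlier ones, and Section~\ref{concl} concludes.

\section{Method}\label{method}

We first deform $F$ into a function $\Psi_z$ of a complex variable $z$, with $\Psi_z\to F$ as $z\to0$. A contour average of $\Psi_z$ turns out to be an everywhere convergent power series in $\rho_1,\rho_2$. We then convert this series into an observable.

We write $\|\cdot\|$ and $\|\cdot\|_2$ for the operator and Hilbert--Schmidt norms, and $\re M=(M+M^\dagger)/2$. We shall repeatedly use the implication
\begin{equation}\label{accr}
\re M\ge H>0\quad\Longrightarrow\quad M\text{ is invertible and }\|H^{1/2}M^{-1}H^{1/2}\|\le1 .
\end{equation}
It holds because $M'=H^{-1/2}MH^{-1/2}$ has $\re M'\ge1$, so that $\|M'v\|\ge\|v\|$ for all $v$.

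Fix $T\ge\sqrt r$. Throughout the paper,
\[
x=\re z>0,\qquad \gamma=|z|/x\ge1,\qquad a=r^{-1/2},\qquad s=\sqrt{u^2+a^2}\quad(u>0).
\]
Define two integral operations,
\begin{equation}
\cI[f](z)=\frac z\pi\int_0^\infty f(z,s)\,du,\qquad
\cK[g]=\frac{4!}{2\pi i}\int_{\re z=x}\frac{e^{Tz}}{T^4z^5}\,g(z)\,dz .
\end{equation}
The second is a classical Riesz mean, and the residue at $0$ gives $\cK[1]=1$. If $g$ is holomorphic and $O(|z|^3)$ on a closed vertical strip in the right half-plane, the line of integration can be moved freely within the strip. From $\int_0^\infty s^{-2}du=\pi\sqrt r/2$ and $\int_{\re z=x}|z|^{-2}|dz|=\pi/x$ we get
\begin{equation}\label{IK}
|\cI[f]|\le\frac{|z|\sqrt r}{2}\,\sup_u s^2|f|,\qquad
|\cK[g]|\le\frac{12\,e^{Tx}}{(Tx)^4}\,\sup_{\re z=x}\frac{|g(z)|}{\gamma^3}.
\end{equation}
Both bounds hold equally for functions with values in a normed space.

\medskip
\noindent\emph{The deformed fidelity.}
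Let $Z_j=z+\rho_j/z$ for $j=1,2$. These matrices are normal. For $q\ge0$, the number $z+q/z$ has real part $x(|z|^2+q)/|z|^2$ and modulus at most $(|z|^2+q)/|z|$. Hence
\begin{equation}\label{Zb}
\re Z_j\ge x,\qquad \re Z_j^{-1}\ge\gamma^{-1}|Z_j|^{-1}\ge x\,(|z|^2+\rho_j)^{-1}.
\end{equation}
So $Z_1+tZ_2^{-1}$ is invertible for every $t\ge0$, and $Z_1Z_2$ has no eigenvalue in $(-\infty,0]$. Only positivity of $\rho_1,\rho_2$ was used here. With the principal square root, we may therefore define
\begin{align}
\Phi_z(\rho_1,\rho_2)&=z\Tr\,(Z_1Z_2+a^2)^{1/2},\\
\Psi_z&=\Phi_z(\rho_1,\rho_2)-\Phi_z(0,\rho_2)-\Phi_z(\rho_1,0)+\Phi_z(0,0).\label{Psi}
\end{align}
Both are holomorphic for $x>0$ and symmetric in the two states. The subtractions will remove the dimension from the bias. The shift $a^2$ will remove it from the variance.

\medskip
\noindent\emph{Resolvent bounds.}
Call a $2d\times2d$ matrix $R$ \emph{admissible} if it is one of $\rho_1\oplus\rho_2$, $\rho_1\oplus0$, $0\oplus\rho_2$ or $0$. Then $\|R\|\le1$ and $\|\sqrt R\|_2\le\sqrt2$. For a block-diagonal matrix $M$, put
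\[
D_M=z^2+izsY+M,\qquad Y=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
For admissible $R$ we have $\re(D_R/z)=x(|z|^2+R)/|z|^2$. By (\ref{accr}), $(|z|^2+R)^{1/2}D_R^{-1}(|z|^2+R)^{1/2}$ has norm at most $\gamma$. It follows that
\begin{equation}\label{R1}
\|D_R^{-1}\|\le\frac1{x|z|},\qquad
\|\sqrt RD_R^{-1}\|,\ \|D_R^{-1}\sqrt R\|\le\frac1x,\qquad
\|\sqrt RD_R^{-1}\sqrt R\|\le\gamma .
\end{equation}
Now take the identity $izsD_R^{-1}Y=1-z^2D_R^{-1}-D_R^{-1}R$. Its right side has norm at most $1+\gamma+1/x$. After multiplication by $\sqrt R$ on the left, it has Hilbert--Schmidt norm at most $\sqrt2(1+2\gamma)$. Thus
\begin{equation}\label{R2}
\|D_R^{-1}\|\le\frac{2|z|+1}{x|z|s},\qquad \|\sqrt RD_R^{-1}\|_2\le\frac5{xs}.
\end{equation}

For any complex block-diagonal $E$ and $k\ge1$, define
\begin{equation}\label{phik}
\phi_k(R;E)=\frac{(-1)^{k-1}}k\,\cK\,\cI\big[\Tr(D_R^{-1}E)^k\big].
\end{equation}
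These integrals converge, and any line $x>0$ may be used. Indeed, for $k\ge2$, applying (\ref{R2}) to two factors and (\ref{R1}) to the rest gives
\begin{equation}\label{geom}
|\Tr(D_R^{-1}E)^k|\le 2d\,(2x+1)^2s^{-2}\,(\|E\|/x^2)^k .
\end{equation}
For $k=1$ only the block-diagonal part of $D_R^{-1}$ matters. Let $\tilde D_R$ be $D_R$ conjugated by $1\oplus(-1)$, which changes the sign of $Y$. That part equals $(D_R^{-1}+\tilde D_R^{-1})/2=D_R^{-1}(z^2+R)\tilde D_R^{-1}$, which is $O(|z|^2/s^2)$ on vertical strips. In every case $\cI[\Tr(D_R^{-1}E)^k]$ is holomorphic and $O(|z|^3)$ on vertical strips.

\medskip
\noindent\emph{The power series.}
Set $\phi(M)=\sum_{k\ge1}\phi_k(0;M)$. Using (\ref{IK}) and (\ref{geom}) on the line $x=k/T$, the term of degree $k\ge2$ is at most a constant times $(eT^2\|M\|/k^2)^k$. Therefore
\begin{equation}\label{growth}
\sum_k|\phi_k(0;M)|\le C'\exp\big(C'\sqrt{\|M\|}\big).
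\end{equation}
The constant $C'$ depends on $d$ and $T$, and will only be used to justify a limit. We claim that, for admissible $R=R_1\oplus R_2$,
\begin{equation}\label{taylor}
\phi(R+E)=\phi(R)+\sum_{k\ge1}\phi_k(R;E),\qquad
\phi(R)=\cK\big[\Phi_z(R_1,R_2)-\Phi_z(0,0)\big],
\end{equation}
where the last integral is taken on any line $x>1$.

To see this, put all terms on one line with $x^2>1+\|E\|$, taking $E=0$ for the second identity. By (\ref{geom}) we may sum under the integrals. On the ball $\|M\|<x^2$, the series $\ell(M)=\sum_k(-1)^{k-1}\Tr(D_0^{-1}M)^k/k$ is the continuous logarithm of $\det D_M/\det D_0$ that vanishes at $M=0$. The first identity then follows from $\det D_{R+E}=\det D_R\,\det(1+D_R^{-1}E)$. For the second, form $Z_1,Z_2$ from $R_1,R_2$, so that $\det D_R=z^{2d}\det(Z_1Z_2+a^2+u^2)$. The eigenvalues $\mu_j$ of $Z_1Z_2+a^2$ avoid $(-\infty,0]$ along the whole path $tR$, $0\le t\le1$. Hence, with principal logarithms,
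\[
\ell(R)=\sum_{j=1}^d\log\Big(1+\frac{\mu_j}{u^2}\Big)-d\log\Big(1+\frac{z^2+a^2}{u^2}\Big).
\]
The integral $\int_0^\infty\log(1+\mu/u^2)\,du=\pi\sqrt\mu$ completes the proof of (\ref{taylor}).

For a $2d\times2d$ matrix $M$ with diagonal blocks $M_1,M_2$, we now define
\begin{equation}\label{hdef}
h(M)=\phi(M_1\oplus M_2)-\phi(M_1\oplus0)-\phi(0\oplus M_2),
\qquad\text{so that}\qquad h(\rho_1\oplus\rho_2)=\cK[\Psi_z].
\end{equation}
Since $D_0^{-1}=(1-isY/z)/(z^2+s^2)$, this series is explicit:
\begin{equation}\label{words}
h(M)=\sum_{k\ge2}\frac{(-1)^{k-1}}k\sum_{w}c_{k,b(w)}\Tr(M_{w_1}\cdots M_{w_k}),\qquad
c_{k,b}=\cK\,\cI\Big[\frac{(-s^2/z^2)^b}{(z^2+s^2)^k}\Big].
\end{equation}
Here $w$ runs over the nonconstant words in $\{1,2\}^k$, and $2b(w)$ is the number of changes of letter when $w$ is read cyclically. The numbers $c_{k,b}$ depend only on $r$ and $T$. They are real, by the symmetry $z\mapsto\bar z$.

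\medskip
\noindent\emph{The observable.}
Let $m$ be a Poisson variable of mean $2n$. Fill each of $m$ registers with $\rho_1$ or $\rho_2$ according to a fair coin, and keep the coin value as a label. With $R=\rho_1\oplus\rho_2$, the joint state of labels and registers is $(R/2)^{\otimes m}$. Write $U_\tau$ for the unitary that permutes tensor factors according to $\tau$. On the registers we measure
\begin{equation}\label{obs}
\mathcal O=\sum_{\tau}(-1)^{k(\tau)-1}\,\frac{c_{k(\tau),b(\tau)}}{n^{k(\tau)}}\;U_\tau .
\end{equation}
The sum runs over the cycles $\tau\in S_m$ that visit both labels. The length of $\tau$ is $k(\tau)$, and $2b(\tau)$ is the number of label changes along it. A cycle and its inverse have the same coefficient, so $\mathcal O$ is Hermitian. Call the outcome $\hat F$.

Its error is controlled by a Gaussian integral. Let $G$ be a $2d\times2d$ matrix of independent standard complex Gaussians, with $\Ex|G_{ij}|^2=1$. We show that
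\begin{equation}\label{gauss}
\Ex(\hat F-F)^2\le\Ex\,\big|h\big(R+G\sqrt R/\sqrt n\big)-F\big|^2 .
\end{equation}
The argument is the variance decomposition of Ref.~\cite{gb} under Poisson sampling, written in the manner of Bargmann's isometry \cite{bargmann}.

Consider first a polynomial $p(M)=\sum_{k\le J}\Tr(W_kM^{\otimes k})$, where each $W_k$ is Hermitian and commutes with permutations of its $k$ factors. Let $\hat p$ be the outcome of measuring $\sum_kn^{-k}\sum_{\mathbf i}(W_k)_{\mathbf i}$, where $\mathbf i$ runs over ordered $k$-tuples of distinct labelled registers. Put
\[
W_{k,j}=\Tr_{j+1,\dots,k}\big[W_k(1\otimes R^{\otimes(k-j)})\big],\qquad V_j=\sum_k\binom kjW_{k,j}.
\]
Then $p(R+E)=\sum_j\Tr(V_jE^{\otimes j})$ for every matrix $E$, and each $V_j$ is Hermitian and commutes with permutations. The number of pairs of a $k$-tuple and an $l$-tuple that share exactly $j$ registers is $\binom kj\binom lj\,j!\,(m)_{k+l-j}$, where $(m)_t=m(m-1)\cdots(m-t+1)$. Such a pair has expectation $2^{-(k+l-j)}\Tr(W_{k,j}W_{l,j}R^{\otimes j})$. Since $\Ex\,(m)_t=(2n)^t$, we obtain
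\begin{equation}\label{second}
\Ex\,\hat p^{\,2}=\sum_j\frac{j!}{n^j}\Tr(V_j^2R^{\otimes j}).
\end{equation}
By Wick's rule, homogeneous polynomials of different degrees in the entries of $G$ are orthogonal, and for every operator $V$,
\begin{equation}\label{wick}
\Ex\,|\Tr(VG^{\otimes j})|^2=\sum_{\alpha\in S_j}\Tr(V^\dagger U_\alpha VU_\alpha^\dagger).
\end{equation}
Taking $V=(\sqrt R)^{\otimes j}V_j$ shows that (\ref{second}) equals $\Ex|p(R+G\sqrt R/\sqrt n)|^2$.

Apply this to $p=h_{\le J}-F$, where $h_{\le J}$ is (\ref{words}) cut off at degree $J$. For $k\ge2$ the kernel $W_k$ is the symmetrization of $\frac{(-1)^{k-1}}k\sum_wc_{k,b(w)}|w\rangle\langle w|$ tensored with the cyclic shift of the $k$ registers. Every $k$-cycle arises from $k$ tuples, so for $m\le J$ the observable is $\mathcal O-F$. Thus
\[
\Ex\big[(\hat F-F)^2\,\mathbf 1_{m\le J}\big]\le\Ex\,\big|h_{\le J}(R+G\sqrt R/\sqrt n)-F\big|^2 .
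\]
Letting $J\to\infty$, with (\ref{growth}) dominating the right side, proves (\ref{gauss}).

\section{Algorithm}\label{alg}

The inputs are $r$, $\epsilon$ and copies of the two states. It is not necessary to know which state has the smaller rank.
\begin{enumerate}
\item With $L=1+\ln r$ and a sufficiently large universal constant $C$, set
\begin{equation}\label{params}
T=\frac{6000\sqrt r}{\epsilon},\qquad n=\frac{C\,r^2}{\epsilon^2L^2\max\{1,\epsilon^2L^2\}}.
\end{equation}
\item Draw $m$ from the Poisson distribution of mean $2n$. If $m>50n$, output $0$ and stop.
\item For each of $m$ registers, choose a label $j\in\{1,2\}$ uniformly at random and load one copy of $\rho_j$.
\item Form the observable $\mathcal O$ of (\ref{obs}) from the labels and the coefficients in (\ref{words}).
\item Measure $\mathcal O$ once and output the result.
\end{enumerate}

\section{Complexity analysis}\label{analysis}

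We ignore the stopping rule of step 2 until the end. Let $G_0$ be the block-diagonal part of $G$, and write $\|\xi\|_{L^2}=(\Ex|\xi|^2)^{1/2}$. Combining (\ref{gauss}), (\ref{hdef}) and (\ref{taylor}) with the triangle inequality gives
\begin{equation}\label{split}
\|\hat F-F\|_{L^2}\le|\cK[\Psi_z]-F|+3\sum_{k\ge1}v_k,\qquad
v_k=\max_{R\ \mathrm{admissible}}\frac{\big\|\cK\,\cI[\Tr(XG_0)^k]\big\|_{L^2}}{k\,n^{k/2}},
\end{equation}
where $X=\sqrt RD_R^{-1}$. We bound the terms in turn. The rank assumption enters only in the first.

\begin{enumerate}
\item \emph{The bias satisfies $|\cK[\Psi_z]-F|\le522\sqrt r/T$.}

First, $\Psi_z\to F$ as $z\to0$ along any ray in the right half-plane. Indeed, $z^2(Z_1Z_2+a^2)\to\rho_1\rho_2$, whose eigenvalues are $f_j^2$ with $f_j\ge0$ and $\sum_jf_j=F$. The numbers $\zeta_j=z\sqrt{\mu_j}$, suitably ordered, satisfy $\zeta_j^2\to f_j^2$ and $\re(\zeta_j/z)>0$. As $\arg z$ is fixed in $(-\pi/2,\pi/2)$, this forces $\zeta_j\to f_j$. So $\Phi_z(\rho_1,\rho_2)\to F$, and the other three terms of (\ref{Psi}) tend to zero in the same way.

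Next we differentiate. For $\Xi=Z_1Z_2+a^2$ one has $\Xi+\frac z2\partial_z\Xi=zZ_1+zZ_2+a^2$, and $\Xi^{-1/2}=\frac2\pi\int_0^\infty(Z_1Z_2+s^2)^{-1}du$. Therefore
\begin{equation}\label{der}
\partial_z\Phi_z=\Tr\big[\Xi^{-1/2}(zZ_1+zZ_2+a^2)\big]
=\frac2\pi\int_0^\infty\big(z\Tr A_1+z\Tr A_2+a^2\Tr A_3\big)\,du,
\end{equation}
where
\[
A_1=(Z_1+s^2Z_2^{-1})^{-1},\qquad A_2=(Z_2+s^2Z_1^{-1})^{-1},\qquad A_3=Z_2^{-1/2}A_1Z_2^{-1/2}.
\]

By symmetry we may assume $\rank\rho_1\le r$. Replacing $\rho_1$ by $0$ changes $Z_1$ and $Z_1^{-1}$ by matrices of rank at most $r$. It therefore turns each $A_i$ into a matrix $A_i^0$ with $\rank(A_i-A_i^0)\le r$. Let $\|\cdot\|_{(r)}$ be the Ky Fan norm, the sum of the $r$ largest singular values. On matrices of rank at most $r$ it equals the trace norm, so
\begin{equation}\label{kyfan}
|\Tr A_i-\Tr A_i^0|\le\|A_i\|_{(r)}+\|A_i^0\|_{(r)} .
\end{equation}

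The following estimates hold for each of the four pairs of arguments in (\ref{Psi}). By (\ref{Zb}), $\re A_1^{-1}\ge H$, where $H=x+xs^2(|z|^2+\rho_2)^{-1}$. By (\ref{accr}), $A_1=H^{-1/2}QH^{-1/2}$ with $\|Q\|\le1$. Decreasingly ordered singular values obey $\sum_{j\le r}\varsigma_j(AB)\le\sum_{j\le r}\varsigma_j(A)\varsigma_j(B)$ \cite{bhatia}, and so $\|A_1\|_{(r)}\le\|H^{-1}\|_{(r)}$. If $q_1\ge q_2\ge\cdots$ are the eigenvalues of $\rho_2$, then
\[
\frac2\pi\int_0^\infty|z|\,\|A_1\|_{(r)}\,du
\le\frac{2\gamma}\pi\sum_{j\le r}\int_0^\infty\frac{(|z|^2+q_j)\,du}{|z|^2+q_j+u^2}
=\gamma\sum_{j\le r}\sqrt{|z|^2+q_j}\le\gamma\,(r|z|+\sqrt r).
\]
The same bound holds for $A_2$. Using (\ref{accr}) with $H=s^2\gamma^{-1}|Z_2|^{-1}$ instead, and the normality of $Z_2$, we get $\|A_3\|\le\gamma/s^2$. Hence $\frac2\pi\int_0^\infty a^2\|A_3\|_{(r)}\,du\le\gamma\sqrt r$.

Apply (\ref{der}) and (\ref{kyfan}) to the first two terms of (\ref{Psi}), and again to the last two. This gives $|\partial_z\Psi_z|\le4\gamma(3\sqrt r+2r|z|)$. Since $\gamma$ is constant along a ray, integration from $0$ yields
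\begin{equation}
|\Psi_z-F|\le\gamma\,\big(12\sqrt r\,|z|+4r|z|^2\big).
\end{equation}
We may thus move the line in $\cK[\Psi_z]$ to $x=1/T$. There $|z|=\gamma/T$, and the right side is at most $16\gamma^3\sqrt r/T$. The claim follows from $\cK[1]=1$, (\ref{IK}) and $192e<522$.

\item \emph{The linear term satisfies $v_1\le100\sqrt{r/n}$.}

The $L^2$ norm of $\Tr(XG_0)$ is the Hilbert--Schmidt norm of the block-diagonal part of $X$, and this remains true after applying $\cK\cI$. We work on the line $x=1/T\le1$. The matrix $B=\sqrt RY\sqrt R$ is Hermitian, and $\sqrt RYD_R=(B+izs)\sqrt R+z^2\sqrt RY$. Hence
\begin{equation}\label{Xsplit}
X=(B+izs)^{-1}\sqrt RY-z^2(B+izs)^{-1}\sqrt RYD_R^{-1}.
\end{equation}
We have $\|(B+izs)^{-1}\|\le1/(xs)$ and $2|z|+1\le3\gamma$. By (\ref{R2}) and (\ref{IK}), $\cI$ of the second term has Hilbert--Schmidt norm at most $3\gamma^3\sqrt{r/2}$. Taking the block-diagonal part does not increase this norm.

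Averaging the first term over $Y\mapsto\pm Y$ shows that its block-diagonal part is $B(B^2+z^2s^2)^{-1}\sqrt RY$. For a nonzero eigenvalue $\beta$ of $B$, put $\zeta=|\beta|/z$. Then
\[
\Big|\cI\Big[\frac{\beta}{\beta^2+z^2s^2}\Big]\Big|=\frac{|\zeta|}{2\,|a^2+\zeta^2|^{1/2}}\le\frac{\sqrt\gamma}2 ,
\]
because one of $|\zeta\pm ia|$ is at least $|\zeta|$ and both are at least $\re\zeta=|\zeta|/\gamma$. So this part contributes at most $\sqrt{\gamma/2}$. The total is at most $3\gamma^3\sqrt r$, and (\ref{IK}) gives $v_1\le36e\sqrt{r/n}\le100\sqrt{r/n}$.

\item \emph{For any matrix $X$ and $\nu=\max\{\|X\|_2,\sqrt k\,\|X\|\}$,}
\begin{equation}\label{moment}
\Ex\,|\Tr(XG_0)^k|^2\le k\,(2\nu^2)^k .
\end{equation}

Every nonconstant monomial in the entries of $G-G_0$ has mean zero. So $\Tr(XG_0)^k$ is the conditional expectation of $\Tr(XG)^k$ given $G_0$, and it suffices to prove (\ref{moment}) for $G$. Take $V=U_\tau X^{\otimes k}$ in (\ref{wick}), where $\tau$ is a $k$-cycle. This gives
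\[
\Ex\,|\Tr(XG)^k|^2=\sum_{\alpha\in S_k}\Tr\big[(X^\dagger X)^{\otimes k}\,U_{\tau^{-1}\alpha\tau\alpha^{-1}}\big].
\]
Each trace is a product over the cycles of $\omega=\tau^{-1}\alpha\tau\alpha^{-1}$. A cycle of length $l$ contributes
\[
0\le\Tr(X^\dagger X)^l\le\|X\|_2^2\,\|X\|^{2l-2}\le k\,(\nu^2/k)^l .
\]
The centralizer of $\tau$ has $k$ elements, so each $\omega$ arises from at most $k$ choices of $\alpha$. The sum is therefore at most
\[
k\,(\nu^2/k)^k\sum_{\omega\in S_k}k^{\#\mathrm{cycles}(\omega)}
=k\,(\nu^2/k)^k\,k(k+1)\cdots(2k-1)\le k\,(2\nu^2)^k .
\]

\item \emph{For $k\ge2$,}
\begin{equation}\label{vk}
v_k\le\frac{100\,T\sqrt r}{n}\Big(\frac{4\nu_k}{\sqrt n}\Big)^{k-2},\qquad
\nu_k=\max\Big\{\min\Big\{\frac{5T\sqrt r}{k},\frac{\sqrt2\,T^2}{k^2}\Big\},\ \frac T{\sqrt k}\Big\}.
\end{equation}

We use the line $x=k/T$. By (\ref{R1}), $\|X\|\le1/x$ and $\|X\|_2\le\sqrt2/x^2$. By (\ref{R2}) and $s\ge a$, also $\|X\|_2\le5\sqrt r/x$. Thus $\nu\le\nu_k$. In addition, $\nu\le\sqrt k\,\|X\|_2\le5\sqrt k/(xs)$. Use this last bound for two of the factors $\nu$ in the square root of (\ref{moment}), and $\nu_k$ for the others. The first inequality of (\ref{IK}) gives
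\[
\big\|\cI[\Tr(XG_0)^k]\big\|_{L^2}\le\tfrac{25}2\,\gamma\,T\sqrt{rk}\;2^{k/2}\nu_k^{k-2}.
\]
The second then gives
\[
v_k\le\frac{300e^2}{k^{9/2}}\cdot\frac{T\sqrt r}{n}\Big(\frac{\sqrt2\,e\,\nu_k}{\sqrt n}\Big)^{k-2},
\]
which implies (\ref{vk}).
\end{enumerate}

The overall complexity now follows by inserting the parameters (\ref{params}). The bias is at most $\epsilon/10$. If $\epsilon L\le1$, then $T\sqrt{r/n}=6000L/\sqrt C$. If $\epsilon L>1$, then $T^2/\sqrt n=6000^2L^2/\sqrt C$. In both cases $\epsilon^2n\ge Cr^2/L^4$, so $T^2/n\le6000^2L^4/(Cr)$, and $L^4/r$ is bounded for $r\ge1$. For a large enough universal $C$ we therefore have
\[
\frac{4\nu_k}{\sqrt n}\le\frac12\max\Big\{1,\frac L{2k}\Big\}^2\qquad\text{for all }k\ge2 .
\]
Since $(L/t)^t\le e^{L/e}\le2\sqrt r$ for all $t>0$, it follows that $\sum_{k\ge2}(4\nu_k/\sqrt n)^{k-2}\le4\sqrt r$. Consequently,
\[
\sum_{k\ge1}v_k\le100\sqrt{\frac rn}+\frac{400\,Tr}{n}
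\le\epsilon\left(\frac{100L^2}{\sqrt{Cr}}+\frac{2.4\times10^6\,L^4}{C\sqrt r}\right)\le\frac\epsilon{30}.
\]
The last step holds for all $r\ge1$ once $C$ is large, because $L^4/\sqrt r$ is bounded.

By (\ref{split}), $\|\hat F-F\|_{L^2}\le\epsilon/5$. By Markov's inequality, each of the events $|\hat F-F|>\epsilon$ and $m>50n$ has probability at most $1/25$. The algorithm thus succeeds with probability at least $23/25$, and it never uses more than $50n$ copies. This proves the theorem.

\section{Analytical Example}\label{example}

Two cases that can be worked by hand show why the dimension drops out.

Suppose first that the states commute, with joint eigenvalues $(p_j,q_j)$. For real $z>0$ we have $\Psi_z=\sum_j\psi(p_j,q_j)$, where
\[
\psi(p,q)=\sqrt{(p+z^2)(q+z^2)+a^2z^2}-z\sqrt{p+z^2+a^2}-z\sqrt{q+z^2+a^2}+z\sqrt{z^2+a^2}.
\]
This tends to $\sqrt{pq}$ as $z\to0$, and it vanishes identically when $p=0$ or $q=0$. At most $r$ levels therefore contribute any error, however large $d$ is. Inequality (\ref{kyfan}) takes the place of this cancellation when the states do not commute.

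Next, the lowest term of (\ref{obs}) is a multiple of $n^{-2}\sum_{i,j}U_{(ij)}$, where $i$ runs over the copies of $\rho_1$ and $j$ over those of $\rho_2$. This is the averaged swap test, with mean $\Tr\rho_1\rho_2$. In its square, two swaps that share one register form a $3$-cycle, and two equal swaps give the identity. Its variance is thus
\[
\frac{\Tr\rho_1\rho_2^2+\Tr\rho_1^2\rho_2}{n}+\frac1{n^2}.
\]
The Gaussian formula agrees. If $G_1,G_2$ are the diagonal blocks of $G$, then $\Ex|\Tr G_1\sqrt{\rho_1}\rho_2|^2=\Tr\rho_1\rho_2^2$ and $\Ex|\Tr G_1\sqrt{\rho_1}G_2\sqrt{\rho_2}|^2=1$. Each Gaussian matrix comes with a factor $\sqrt{\rho_j}$, so a closed index loop contributes $\Tr\rho_j=1$ rather than $d$.

\section{Discussion}\label{disc}

States of dimension $r$ satisfy our rank assumption, so (\ref{lower}) shows that (\ref{main}) is optimal up to a constant factor for large $r$ and all $\epsilon$ below a universal constant. For bounded $r$ and $d\ge2$, it matches the $\Omega(1/\epsilon^2)$ bound for pure states \cite{all}. The hard instances of Ref.~\cite{wanglb} take one state to be maximally mixed, so they commute. A promise of commutativity therefore does not reduce the worst-case number of copies.

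When both ranks are at most $r$, the theorem improves on Ref.~\cite{lt} by the factor $L^2\max\{1,\epsilon^2L^2\}$. The same gain applies to the worst-case bounds for a known reference \cite{wangref,leejo}, since copies of a known state can be prepared. When only one rank is bounded, the theorem also lowers the dependence on accuracy from $\epsilon^{-4}\log^2(1/\epsilon)$ \cite{unwt} to $\epsilon^{-2}$, which answers the minimum-rank question of Lowe and Tan. With no promise at all, $\Theta(d^2/\log^4d)$ copies are necessary and sufficient at small fixed accuracy, so estimating fidelity is strictly cheaper than tomography.

The comparison with Ref.~\cite{mrp} depends on the meaning of $\kappa$. That work requires the eigenvalues to lie in $[1/\kappa,1]$. The rank is then at most $\kappa$, and our algorithm uses $O(\kappa^2/(\epsilon^2(1+\ln\kappa)^2))$ copies with no commutativity assumption. The count of Ref.~\cite{mrp}, with the gate cost of its swaps removed, is $O(\kappa^2/\epsilon^7)$ copies.

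If $\kappa$ is read only as the ratio of the extreme eigenvalues, no algorithm can have cost polynomial in $\kappa$, $N$ and $1/\epsilon$. Take $\rho_2=1/d$, and let $\rho_1$ be either $1/d$ or a state with half of its eigenvalues $3/(2d)$ and half $1/(2d)$ in an unknown basis. The fidelity is $1$ or $(\sqrt3+1)/\sqrt8<0.97$, and telling the two cases apart takes $\Omega(d)$ copies \cite{ow}. Here $\kappa\le3$. Tensoring both states with a fixed mixed qubit keeps $\kappa$ away from $1$ as well, without changing the argument.

Our result concerns copies and not running time. The observable (\ref{obs}) is explicit and its coefficients do not depend on $d$, but it has exponentially many terms, and we have not shown that it can be measured with a number of gates polynomial in $r/\epsilon$. The best running time we know of for general states remains the $\widetilde O(r^2/\epsilon^5)$ of Ref.~\cite{unwt}. We have also made no attempt to optimize the constants.

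\section{Conclusion}\label{concl}

We have shown that the fidelity of two unknown states, one of which has rank at most $r$, can be estimated to additive error $\epsilon$ from $O\big(r^2/(\epsilon^2L^2\max\{1,\epsilon^2L^2\})\big)$ copies, where $L=1+\ln r$. Together with Wang's lower bound, this determines the copy complexity up to a constant factor. The estimator is one measurement of a weighted sum of cyclic permutations, and it needs no tomography. Whether a circuit of polynomial size can reach the same number of copies remains open.

\end{document}
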